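\documentclass{amsart}
\usepackage{mathtools,amssymb}
\usepackage[unicode]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{propositiondefinition}[theorem]{Proposition-Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Mapping class groups on uniformly convex spaces]{Fixed points of mapping class groups on uniformly convex Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

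\begin{abstract}
We prove that, for every uniformly convex Banach space, every affine isometric action of a mapping class group of sufficiently large genus on that space has a fixed point. The same holds for affine actions whose linear parts obey a given uniform bound, and the genus required depends only on this bound and on the modulus of convexity. In particular, mapping class groups have the fixed point property on \(L^p\)-spaces for a range of exponents that exhausts \((1,\infty)\) as the genus grows, and their finite Schreier graphs are eventually expanders with respect to any given uniformly convex space. The proof constructs a finitely supported probability measure on the group that halves the displacement of every point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and summary of results}

Mapping class groups are often compared with lattices in semisimple Lie groups, and affine actions on Banach spaces provide a sharp test of this comparison. A countable group has Kazhdan's property (T) exactly when its affine isometric actions on Hilbert spaces have fixed points. The corresponding property for other Banach spaces, studied systematically by Bader--Furman--Gelander--Monod~\cite{BFGM}, is much stronger. Lattices in simple groups of higher rank have it for all uniformly convex spaces, by work of Oppenheim~\cite{Opp} and de~Laat--de~la~Salle~\cite{dLdlS}. By contrast, every hyperbolic group, with or without property (T), acts properly on an \(\ell^p\)-space for large \(p\)~\cite{Yu}.

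For mapping class groups, attention has centred on the Hilbert space question, which appears on Ivanov's list~\cite{Iv}. Nowak~\cite{No} proved property (T) for their quotients by the terms of the lower central series of the Torelli group. A recent preprint of Yang~\cite{Ya}, which we know only by its title and do not use, announces a classification of the mapping class groups with property (T). However, property (T) by itself yields fixed points on \(L^p\) only for \(p<2+\varepsilon\), where \(\varepsilon>0\) depends on the group~\cite{BFGM}. As far as we know, it has remained open whether any mapping class group of large genus has the fixed point property on, say, \(L^4\). We settle this problem in large genus for every uniformly convex space.

\begin{theorem}\label{main}
Let \(\omega:(0,2]\to(0,1]\) be a function and let \(M\geq1\). There exists \(g_0\) with the following property. Let \(G\) be the mapping class group of a compact connected oriented surface of genus \(g\geq g_0\) with at most one boundary component, and let \(X\) be a Banach space with modulus of convexity at least \(\omega\). Then every affine action of \(G\) on \(X\) whose linear parts have norm at most \(M\) has a fixed point.
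\end{theorem}

\noindent Our \(g_0\) is not explicit, and we do not claim that it can be chosen independently of \(\omega\) and \(M\). The theorem contains property (T) in large genus, for which we claim no priority; in particular, it is incompatible with the main claim of Andersen's preprint~\cite{An}.

Closest to ours in method is the work of Sauer--Schesler~\cite{SS}. Extending an argument of Nitsche for \(\operatorname{Aut}(F_n)\), they deduce property (T) in large rank from \emph{absorption} relations, by which a product of two generators is conjugate to one of its factors. We take this idea from them, in a double coset form. Their proof relies on harmonic basepoints in Hilbert space and on a symmetry under signed permutations, and they point out that mapping class groups do not fit their framework. We use neither tool. Instead, we play exponential gains against polynomial losses.

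In Section~\ref{sec2}, we study \emph{ladders}, which are sequences of commuting group elements \(u_k\) related to one another by local symmetries. Suppose that the points fixed by these symmetries are moved a bounded distance by products of distinct \(u_k\). We show that the average \(\prod_{k=1}^n\frac12(1+u_k)\) then reduces displacement exponentially in \(n\), with an error term that does not grow with \(n\).

Next, in Section~\ref{sec3}, we find two such ladders in mapping class groups. The first pushes the feet of handles around a tube, and its boundedness is an absorption relation. The second consists of Dehn twists joining two rows of handles. It has no absorption relation, and we derive its boundedness from that of the first by uniform convexity.

Finally, in Section~\ref{sec4}, we apply the first ladder in the dual space to find almost fixed points for subsurfaces at polynomial cost. The use of a commuting subgroup in this step is in the spirit of Shalom's splitting theorem~\cite{Sh}. We then cut the surface into blocks and use the second ladder to repair all junctions at once. This proves Theorem~\ref{main}, along with the following consequences.

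\begin{corollary}\label{cor}
Let \(P\geq2\), and let \(X\) be a uniformly convex Banach space. For \(G\) as above of sufficiently large genus, with finite generating set \(\cS\), the following hold.
\begin{enumerate}
\item Every affine isometric action of \(G\) on a commutative or noncommutative \(L^p\)-space with \(P/(P-1)\leq p\leq P\) has a fixed point.
\item There is a constant \(C\) such that, for every finite transitive \(G\)-set \(\Omega\) and every \(f:\Omega\to X\) of mean zero,
\[
\sum_{o\in\Omega}\norm{f(o)}^2\leq C\sum_{s\in\cS}\sum_{o\in\Omega}\norm{f(so)-f(o)}^2.
\]
\item The boundary of every non-elementary hyperbolic quotient of \(G\) has Ahlfors-regular conformal dimension at least \(P\).
\end{enumerate}
\end{corollary}

\subsection*{Notation and conventions}
Banach spaces are real. Unless we say otherwise, an \emph{action} is an action by affine isometries. For a finite subset \(\cS\) of the acting group, we put
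\[
D_\cS(x)\coloneqq\max_{s\in\cS}\norm{sx-x}.
\]
A word of length \(\ell\) in \(\cS^{\pm1}\) moves \(x\) by at most \(\ell D_\cS(x)\).

A \emph{mean} \(\mu\) is a finite convex combination of group elements. It acts as a \(1\)-Lipschitz affine map, whose linear part we denote by \(\bar\mu\). We shall constantly use the inequalities
\begin{gather}
\norm{sy-y}\leq\norm{sx-x}+2\norm{x-y},\qquad
\norm{\mu\mu'x-x}\leq\norm{\mu x-x}+\norm{\mu'x-x},\label{triv1}\\
\norm{s\mu x-\mu x}\leq\norm{sx-x}\quad\text{whenever \(s\) commutes with \(\mu\)}.\label{triv2}
\end{gather}
Given commuting elements \(u_k\) and a finite set \(J\) of indices, we write
\[
u_J\coloneqq\prod_{k\in J}u_k,\qquad \nu_J\coloneqq\prod_{k\in J}\frac{1+u_k}{2}.
\]
Intervals of indices are intervals of integers. The letter \(C\) denotes constants that may change from line to line.

Surfaces are oriented. The group \(\Mod(F)\) consists of the isotopy classes of compactly supported orientation-preserving homeomorphisms fixing \(\partial F\) pointwise, and \(t_\gamma\) is the Dehn twist about \(\gamma\). For a subsurface \(F\) of an ambient surface, we also write \(\Mod(F)\) for its image in the ambient group. The surface obtained by cutting \(F\) along an arc \(\sigma\) is denoted by \(F\setminus\sigma\).

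\section{Averaging in uniformly convex spaces}\label{sec2}

This section contains the general analytic estimates; no surfaces appear in it.

\subsection{Geometric preliminaries}
We shall use uniform convexity in the following quantitative form.

\begin{definition}
Let \(q\geq2\), \(c>0\), and \(\Lambda\geq1\). A norm is \emph{\((q,c)\)-convex} if
\begin{equation}\label{convex}
\forall v,w,\quad \Bigl\lVert\frac{v+w}{2}\Bigr\rVert^q+c\norm{v-w}^q\leq\frac{\norm{v}^q+\norm{w}^q}{2}.
\end{equation}
An action on a \((q,c)\)-convex Banach space \(X\) is \emph{\((q,c,\Lambda)\)-regular} if \(X^\ast\) has a \((q,c)\)-convex norm that is invariant under the contragredient representation and lies within a factor \(\Lambda\) of the dual norm.
\end{definition}

By a theorem of Pisier~\cite{Pi}, every superreflexive space has an equivalent norm that is \((q,c)\)-convex for some \(q\) and \(c\). This will reduce Theorem~\ref{main} to regular actions. Until then, we fix \((q,c,\Lambda)\), and all constants may depend on it.

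\begin{lemma}[cf.\ Pisier~\cite{Pi}]\label{estimates}
Let a group act on a \((q,c)\)-convex space.
\begin{enumerate}
\item\label{heat} Let \(\cT\) be a finite non-empty set of group elements, let \(T\geq1\) be an integer, and put
\[
\mu\coloneqq\frac1{|\cT|}\sum_{z\in\cT}\frac{1+z}{2},\qquad E=E_{\cT,T}\coloneqq\frac1T\sum_{i=0}^{T-1}\mu^i.
\]
Then \(\norm{Ex-x}\leq TD_\cT(x)\) for all \(x\), and \(\norm{(\bar z-1)\bar E}\leq(|\cT|/(cT))^{1/q}\) for all \(z\in\cT\).
\item\label{martingale} If \(u_1,\dotsc,u_m\) commute and \(x_j\coloneqq\nu_{[1,j]}x\), then
\[
c\sum_{j=1}^m\norm{u_jx_{j-1}-x_{j-1}}^q\leq\max_{J\subseteq[1,m]}\norm{u_Jx-x}^q.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim of part~\ref{heat} follows from \eqref{triv1}. By \eqref{convex} and convexity,
\[
\norm{\bar\mu v}^q\leq\norm{v}^q-\frac{c}{|\cT|}\sum_{z\in\cT}\norm{\bar zv-v}^q.
\]
Telescoping gives \(\sum_{i<T}\norm{(\bar z-1)\bar\mu^iv}^q\leq c^{-1}|\cT|\norm{v}^q\), and Jensen's inequality gives the second claim.

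For part~\ref{martingale}, let \(V_j\) be the average of \(\norm{u_Jx_j-x}^q\) over all \(J\subseteq[j+1,m]\). The point \(u_Jx_j\) is the midpoint of \(u_Jx_{j-1}\) and \(u_Ju_jx_{j-1}\). Hence \eqref{convex} gives \(V_j+c\norm{u_jx_{j-1}-x_{j-1}}^q\leq V_{j-1}\), and we sum over \(j\).
\end{proof}

The next two lemmata take the place of orthogonality.

\begin{lemma}\label{three}
There exists \(\vartheta<1\) with the following property. Let \(P_1,P_2,P_3\) be linear projections of norm at most \(1\) on a \((q,c)\)-convex space. Suppose that a vector \(p\) satisfies
\[
\norm{p-P_1p}=\norm{p-P_2p}=\norm{p-P_3p}\eqqcolon e,\qquad P_1P_2p=P_3P_1p=P_3P_2p=0.
\]
Then \(\norm{P_1p}\leq\vartheta e\).
\end{lemma}

\begin{proof}
For every \(v\), we have \(\norm{P_1v}\leq\norm{\frac12(v+P_1v)}\), so that \eqref{convex} yields
\begin{equation}\label{proj}
\norm{P_1v}^q+2c\norm{v-P_1v}^q\leq\norm{v}^q.
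\end{equation}
Put \(t\coloneqq\norm{P_1p}\). Since \(P_1p=P_1(p-P_2p)\), we have \(t\leq e\), and we may assume that \(e=1\). By \eqref{proj} with \(v=p-P_2p\),
\[
\norm{p-P_1p-P_2p}\leq\varepsilon(t)\coloneqq\bigl((1-t^q)/(2c)\bigr)^{1/q}.
\]
Applying \(P_3\) gives \(\norm{P_3p}\leq\varepsilon(t)\), and hence \(\norm{p}\leq1+\varepsilon(t)\). Now \eqref{proj} with \(v=p\) gives \(t^q+2c\leq(1+\varepsilon(t))^q\), which fails for all \(t\) close to \(1\).
\end{proof}

\begin{lemma}\label{unique}
Let a group \(K\) act on a uniformly convex space. The closed convex hull of an orbit contains at most one fixed point.
\end{lemma}

\begin{proof}
Suppose that it contains two, and take one of them as origin, so that the action is linear and the other is an invariant vector \(y\neq0\). The functionals of norm \(1\) taking the value \(\norm{y}\) at \(y\) form a non-empty invariant convex set, which is weakly compact by reflexivity. By the Ryll-Nardzewski fixed point theorem, one of them is \(K\)-invariant. It is then constant on the hull, which is absurd.
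\end{proof}

\subsection{Ladders}
We now isolate the algebraic structure that produces exponential gains.

\begin{definition}
A \emph{ladder} consists of a group \(\Gamma\), an automorphism \(\tau\) of \(\Gamma\), an element \(u_0\in\Gamma\), and a finite set \(\cZ_0\subset\Gamma\). We require that \(u_k\coloneqq\tau^k(u_0)\) and \(\cZ_k\coloneqq\tau^k(\cZ_0)\), for \(k\in\bZ\), generate \(\Gamma\) and satisfy the following:
\begin{enumerate}
\item the elements \(u_k\) commute with one another;
\item the elements of \(\cZ_0\) commute with \(u_k\) for \(k\notin\{0,1\}\);
\item \(u_1\in\langle\cZ_0\rangle u_0\langle\cZ_0\rangle\).
\end{enumerate}
We write \(\Gamma_{[a,b]}\) for the subgroup generated by \(u_a,\dotsc,u_b\) and \(\cZ_a,\dotsc,\cZ_{b-1}\).

The ladder is \emph{bounded} if there is a constant \(K\) such that
\[
\norm{u_Jx-x}\leq K\norm{u_0x-x}
\]
for every action of \(\Gamma\) on a \((q,c)\)-convex space, every point \(x\) fixed by all the \(\cZ_k\), and every finite \(J\subset\bZ\).
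\end{definition}

Replacing \(u_0\) by \(u_0^{-1}\) turns a bounded ladder into a bounded ladder.

\begin{lemma}[cf.\ Sauer--Schesler~{\cite[\S2]{SS}}]\label{absorb}
If \(u_0u_1\in\langle\cZ_0\rangle u_0\langle\cZ_0\rangle\), then the ladder is bounded.
\end{lemma}

\begin{proof}
Suppose that \(J\) meets \(\{k,k+1\}\). Replacing \(J\cap\{k,k+1\}\) by another non-empty subset of \(\{k,k+1\}\) does not change the double coset of \(u_J\) modulo \(\langle\cZ_k\rangle\), and so does not change \(\norm{u_Jx-x}\). Such moves connect every non-empty \(J\) to \(\{0\}\).
\end{proof}

\begin{proposition}\label{decay}
For every bounded ladder, there exist \(C\) and \(\theta<1\) with the following property. Let \(n\geq1\), let \(\Gamma_{[1,n]}\) act on a \((q,c)\)-convex space, and let \(x\) be a point moved at most \(\delta\) by \(\cZ_1,\dotsc,\cZ_{n-1}\). Put
\[
x'\coloneqq\nu_{[1,n]}x,\qquad \eta\coloneqq C\bigl(\delta+\theta^n\norm{u_1x-x}\bigr).
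\]
Then, for every interval \(I\subseteq[1,n]\) with at most three elements:
\begin{enumerate}
\item \(\norm{x'-\nu_{[1,n]\setminus I}x}\leq\eta\);
\item \(\norm{u_kx'-x'}\leq2\eta\) for all \(k\in[1,n]\);
\item \(\norm{zx'-x'}\leq\norm{zx-x}+2\eta\) for every affine isometry \(z\) that commutes with \(u_k\) for all \(k\in[1,n]\setminus I\).
\end{enumerate}
\end{proposition}

\begin{proof}
We first make boundedness robust. Fix \(m\) with \((cm)^{1/q}\geq2(K+1)\). We claim that there is \(r\geq m\) such that
\begin{equation}\label{robust}
\norm{u_Jy-y}\leq(K+1)\norm{u_0y-y}+r\max_{-r\leq k<r}D_{\cZ_k}(y)
\end{equation}
for every action of \(\Gamma_{[-r,r]}\) on a \((q,c)\)-convex space, every point \(y\), and every \(J\subseteq[-m,m]\).

Otherwise, choose a counterexample \(y_r\) for each \(r\), rescaled so that the left-hand side equals \(1\). After passing to a subsequence, we may assume that \(J\) does not depend on \(r\). Every element of \(\Gamma\) is a word in \(u_0\) and the \(\cZ_k\), so it moves \(y_r\) a bounded distance as \(r\to\infty\). Thus \(\Gamma\) acts on the ultraproduct based at \(y=(y_r)\), which is again \((q,c)\)-convex. The point \(y\) is fixed by all the \(\cZ_k\), while \(\norm{u_Jy-y}=1\) and \(\norm{u_0y-y}\leq1/(K+1)\). This contradicts boundedness and proves the claim.

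Now put \(d_k(J)\coloneqq\norm{u_k\nu_Jx-\nu_Jx}\). By \eqref{triv2}, this quantity does not increase when \(J\) is enlarged. If \(k,k+1\notin J\), then \(\cZ_k\) moves \(\nu_Jx\) by at most \(\delta\), so the third ladder axiom gives
\begin{equation}\label{slide}
|d_{k+1}(J)-d_k(J)|\leq C\delta.
\end{equation}
Let \(\ell\coloneqq2r+1\), and put \(f_i\coloneqq d_{\ell i+1}([1,\ell i])\) whenever \(\ell i<n\). Suppose that \(\ell(i+1)<n\), and let \(J\coloneqq[1,\ell i]\) and \(a\coloneqq\ell i+r+1\). We apply Lemma~\ref{estimates}(\ref{martingale}) to \(u_a,\dotsc,u_{a+m-1}\) and the point \(\nu_Jx\), bounding the right-hand side by the translate of \eqref{robust} to \([a-r,a+r]\). This yields \(j\in[0,m-1]\) with
\[
d_{a+j}(J\cup[a,a+j-1])\leq\tfrac12d_a(J)+r\delta.
\]
Use \eqref{slide} to pass from the index \(\ell i+1\) to \(a\) on the right, and from \(a+j\) to \(\ell(i+1)+1\) on the left. After enlarging the set on the left, we obtain \(f_{i+1}\leq\frac12f_i+C\delta\), and hence
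\[
f_i\leq2^{-i}\norm{u_1x-x}+C\delta.
\]

Suppose that at least \((n-3)/2\) indices lie below \(I\), and take \(i\) maximal with \(\ell i<\min I\). For \(k\in I\), we get
\begin{equation}\label{small}
d_k([1,n]\setminus I)\leq d_k([1,\ell i])\leq f_i+C\delta\leq C\bigl(\delta+\theta^n\norm{u_1x-x}\bigr),
\end{equation}
where \(\theta\coloneqq2^{-1/(2\ell)}\). Otherwise, at least \((n-3)/2\) indices lie above \(I\), and we argue downwards from \(n\). Since \(\norm{u_nx-x}\leq\norm{u_1x-x}+Cn\delta\) and \(n\theta^n\) is bounded, the same bound holds in this case. The first assertion follows from \eqref{small} and \eqref{triv1}, the second from \eqref{small} with \(I=\{k\}\), and the third from the first, \eqref{triv1}, and \eqref{triv2}.
\end{proof}

\section{Ladders in mapping class groups}\label{sec3}

We now construct the two bounded ladders that we need.

\subsection{Topological preliminaries}\label{prelim}
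We attach a \emph{handle} to a surface by deleting two small discs, its \emph{feet}, and joining the resulting circles by an arch-shaped cylinder. Let \(\Sigma_g\) be the rectangle \([0,g]\times[-1,1]\) with one handle in each \emph{column} \([k-1,k]\times[-1,1]\), its feet centred at \((k-\frac23,0)\) and \((k-\frac13,0)\). Consider the following curves:
\begin{itemize}
\item \(a_k\) surrounds the left foot of handle \(k\);
\item \(b_k\) runs over handle \(k\) and returns along the segment between its feet;
\item \(c_k\) surrounds the right foot of handle \(k\), the left foot of handle \(k+1\), and the segment between them.
\end{itemize}
Let \(\cS_g\) be the set of the \(3g-1\) twists about these curves, and write \(D_g\coloneqq D_{\cS_g}\). We regard \(\Sigma_h\) as the union of the first \(h\) columns of \(\Sigma_g\).

We use the following standard facts about compact connected surfaces. For the first five, see Farb--Margalit~\cite[Ch.~1--5]{FM}; for the last, see~\cite[Thm.~5.1]{Ko}.
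\begin{enumerate}
\item[(F1)] The set \(\cS_g\) generates \(\Mod(\Sigma_g)\).
\item[(F2)] Two non-separating simple arcs in \(F\) with the same endpoints on one boundary component differ by an element of \(\Mod(F)\). The stabiliser of a non-separating arc \(\sigma\) is \(\Mod(F\setminus\sigma)\).
\item[(F3)] If \(a\) and \(b\) meet once, then \(t_bt_a(b)=a\). In a four-holed sphere, the product of the four boundary twists equals the product of the twists about three interior curves (the lantern relation).
\item[(F4)] Cap a boundary component \(\partial\) with a disc, and suppose that the capped surface has negative Euler characteristic. Modulo \(t_\partial\), the kernel of the induced map of mapping class groups is the fundamental group of the capped surface. A simple loop corresponds to \(t_\gamma t_{\gamma'}^{-1}\), where \(\gamma\), \(\gamma'\), and \(\partial\) bound a neighbourhood of the loop.
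\item[(F5)] The inclusion of a subsurface is injective on mapping class groups if every complementary component has positive genus.
\item[(F6)] If \(F\) has genus at least \(3\), then \(\Mod(F)\) is perfect.
\end{enumerate}

To each curve \(\gamma\) among the \(a_k\), \(b_k\), and \(c_k\), we associate an arc \(\alpha_\gamma\) with ends on the bottom edge. The arc for \(b_k\) rises vertically to the left foot of handle \(k\), crosses the handle, and descends vertically from the right foot. The arc for \(a_k\) closely surrounds the left foot and the left leg of that arc. The arc for \(c_k\) surrounds the right foot and right leg of the arc for \(b_k\), together with the arc for \(a_{k+1}\). These arcs are \emph{pairwise disjoint}. If \(\beta_\gamma\) is the segment of the bottom edge between the ends of \(\alpha_\gamma\), then \(\alpha_\gamma\cup\beta_\gamma\) is isotopic to \(\gamma\). The \(2g\) arcs for the \(a_k\) and \(b_k\) cut \(\Sigma_g\) into a disc, and we call them the \emph{cutting arcs}.

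\subsection{The tube}
Let \(W\) be the cylinder \(S^1\times\bR\) with a handle in each \emph{layer} \(S^1\times[k-\frac12,k+\frac12]\), \(k\in\bZ\). The feet of this handle are centred at heights \(k\pm\frac14\) on a fixed vertical line. Let \(\sigma\) be the opposite vertical line, let \(\gamma_s\coloneqq S^1\times\{s\}\), and let \(W_I\) be the union of the layers with index in \(I\).

\begin{propositiondefinition}\label{tube}
Let \(u_k\coloneqq t_{\gamma_k}t_{\gamma_{k-1/2}}^{-1}\), and let \(\cZ_0\) be a finite generating set of \(\Mod(W_{[0,1]}\setminus\sigma)\). With \(\tau\) induced by translation, these data define a bounded ladder in the subgroup of \(\Mod(W)\) that they generate. We call it the \emph{tube ladder}.
\end{propositiondefinition}

\begin{proof}
The commutation relations hold by disjointness of supports. The element \(u_k\) pushes the lower foot of handle \(k\) once around the cylinder. Thus \(u_J\sigma\) is obtained from \(\sigma\) by pushing out a horizontal \emph{finger} past the lower foot of each handle in \(J\), with all fingers on the same side of \(\sigma\).

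In \(W_{[0,1]}\), the arcs \(u_0\sigma\), \(u_1\sigma\), and \(u_0u_1\sigma\) can therefore be regarded as arcs in \(W_{[0,1]}\setminus\sigma\) with the same endpoints. Each is non-separating, because the feet that it cuts off are joined by handles to feet that it does not cut off. By (F2), the three arcs differ by elements of \(\langle\cZ_0\rangle\), and so \(u_0\), \(u_1\), and \(u_0u_1\) lie in one double coset. Now apply Lemma~\ref{absorb}.
\end{proof}

By (F5), an embedding of \(W_{[1,n]}\) into a surface \(F\) induces a homomorphism \(\Gamma_{[1,n]}\to\Mod(F)\). Replacing the \(u_k\) by their inverses moves the fingers to the other side of \(\sigma\). The next lemma says what a single \(u_k\) adds to the stabiliser of \(\sigma\).

\begin{lemma}\label{generation}
Let \(F\) be a compact connected surface of genus at least \(2\), and let \(\hat\sigma\) be a simple arc joining two different boundary components. Suppose that a layer \(W_{\{k\}}\) is embedded in \(F\) and meets \(\hat\sigma\) exactly in \(\sigma\cap W_{\{k\}}\). Then \(\Mod(F\setminus\hat\sigma)\) and \(u_k\) generate \(\Mod(F)\).
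\end{lemma}

\begin{proof}
Let \(H\) be the subgroup that they generate. Call a simple closed curve \emph{good} if it meets \(\hat\sigma\) once and gives a non-separating arc in \(F\setminus\hat\sigma\). Let \(b\) be a curve over the handle of the layer that meets \(\gamma_k\) once and misses \(\gamma_{k-1/2}\) and \(\hat\sigma\). Then \(\gamma_k\) is good and \(t_bu_k(b)=\gamma_k\), so that \(t_{\gamma_k}\in H\). By (F2), the twist about every good curve lies in \(H\).

Let \(\partial\) be a boundary component met by \(\hat\sigma\). The group \(\Mod(F\setminus\hat\sigma)\) surjects onto the mapping class group of the surface obtained by capping \(\partial\), so it suffices to show that \(H\) contains the kernel in (F4). The fundamental group of the capped surface is generated by non-separating simple loops avoiding \(\hat\sigma\). For such a loop, one of the curves \(\gamma,\gamma'\) in (F4) is good and the other misses \(\hat\sigma\).

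It remains to treat \(t_\partial\). Choose two disjoint curves in \(F\setminus\hat\sigma\) whose union does not separate it, and join them to \(\partial\) by disjoint arcs missing \(\hat\sigma\). Together with \(\partial\) and a good curve, they bound a four-holed sphere. Of the three interior curves in its lantern relation, we can take two to be good and the third to miss \(\hat\sigma\). Hence \(t_\partial\in H\).
\end{proof}

\subsection{The double row}\label{doublerow}
Let \(S\) be the strip \([-1,1]\times\bR\) with two handles in each \emph{row} \([-1,1]\times[k-\frac12,k+\frac12]\), one on either side of the \emph{seam} \(\{0\}\times\bR\). All four feet are centred at height \(k\). Let \(L\) and \(R\) be the left and right halves of \(S\), and let \(S_I\), \(L_I\), and \(R_I\) be the parts lying in the rows with index in \(I\).

In this subsection, \(u_k\) denotes the twist about the curve surrounding the two inner feet of row \(k\) and the segment between them. We let \(\cZ_0\) be the union of finite generating sets of \(\Mod(L_{[0,1]})\) and \(\Mod(R_{[0,1]})\), and we let \(\cZ_k\) be its translates.

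For \(2\leq n\leq m\leq g-n\), we can \emph{fold} \(S_{[1,n]}\) onto the columns \(m-n+1,\dotsc,m+n\) of \(\Sigma_g\). The rows become nested arches. The \(k\)-th arch has its legs in columns \(m+1-k\) and \(m+k\), and it passes above the handles in between. Up to translation, we use the same identification in all left legs, and the same in all right legs. We choose these so that:
\begin{itemize}
\item the elements of \(\cZ_k\) become words of bounded length in those elements of \(\cS_g\) that are supported in columns \(m-k,m+1-k\) or in columns \(m+k,m+k+1\);
\item \(u_k\) becomes the twist about the curve surrounding the right foot of handle \(m+1-k\), the left foot of handle \(m+k\), and an arc joining them from above; in particular, \(u_1\) becomes \(t_{c_m}\).
\end{itemize}

By folding and (F1), the \(u_k\) and \(\cZ_k\) generate \(\Mod(S)\), while the \(\cZ_k\) generate \(\Mod(L)\times\Mod(R)\). The curves of \(u_0\) and \(u_1\) each consist of a non-separating arc in \(L_{[0,1]}\) and one in \(R_{[0,1]}\). After sliding their ends along the seam, we see from (F2) that \(u_0\) and \(u_1\) are conjugate under \(\langle\cZ_0\rangle\). Thus we have a ladder, the \emph{double row ladder}.

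\begin{theorem}\label{rows}
The double row ladder is bounded.
\end{theorem}

For the proof, fix an action of \(\Mod(S)\) on a \((q,c)\)-convex space. A \emph{band} is a thin neighbourhood of a simple arc in \(R\) with both ends on the seam. For a band \(\rho\), put \(K_\rho\coloneqq\Mod(L\cup\rho)\).

\begin{lemma}\label{band}
Let \(\rho\) be a band, and let \(x\) be fixed by \(\Mod(L)\).
\begin{enumerate}
\item\label{band1} The closed convex hull of \(K_\rho x\) contains a unique \(K_\rho\)-fixed point \(Q_\rho x\). The map \(Q_\rho\) is a \(1\)-Lipschitz affine retraction of \(\Fix(\Mod(L))\) onto \(\Fix(K_\rho)\). Moreover, \(\norm{x-Q_\rho x}\leq C\norm{vx-x}\), where \(C\) and \(v\in K_\rho\) depend neither on \(x\) nor on the action.
\item\label{band2} Let \(\rho'\) be a band disjoint from \(\rho\) whose ends both lie above, both below, or both between the ends of \(\rho\). If \(x\) is fixed by \(K_{\rho'}\), then \(Q_\rho x\) is fixed by \(\Mod(L\cup\rho\cup\rho')\).
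\end{enumerate}
\end{lemma}

\begin{proof}
Put \(F\coloneqq L\) for part~\ref{band1} and \(F\coloneqq L\cup\rho'\) for part~\ref{band2}, so that \(x\) is fixed by \(\Mod(F)\). Suppose first that no end of \(\rho'\) lies above the upper end of \(\rho\). Let \(\hat\sigma\) be an arc cutting across \(\rho\), and choose \(k_0\) above the ends of \(\rho\).

We embed \(W_{[1,\infty)}\) into \(L\cup\rho\) as a nested family of layers, with \(\sigma\) running along \(\hat\sigma\). The \(k\)-th layer passes through \(\rho\), climbs within distance \(2^{-k}\) of the seam to row \(k_0+k\), and crosses the left half of this row, whose handle it contains. It then descends near the left edge of \(L\) and returns to the lower end of \(\rho\). Let \(v_k\in K_\rho\) be the images of the commuting elements of the tube ladder. Inverting them if necessary, we may assume that their fingers climb along the seam. Until the end of this proof, \(\nu_J\) is formed from the \(v_k\).

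The finite sets of the tube ladder map into \(\Mod(L)\), so Proposition~\ref{decay} applies with \(\delta=0\). Taking \(I=\{n\}\), we see that \(\nu_{[1,n]}x\) converges to a point \(y\) with \(\norm{x-y}\leq C\norm{v_1x-x}\). The second assertion of that proposition gives \(v_1y=y\). Taking \(I=\{1\}\) and shifting repeatedly, we see that \(y=\lim_n\nu_{[j,n]}x\) for every \(j\).

Let \(f\in\Mod(F)\), represented by a homeomorphism with compact support in the interior of \(F\). If \(j\) is large and \(J\subset[j,\infty)\) is finite, then the arc \(v_J\hat\sigma\) misses this support. By (F2), it follows that \(v_J^{-1}fv_J\in\Mod(F)\), so that \(f\) fixes \(v_Jx\). Hence \(f\) fixes \(y\). By Lemma~\ref{generation}, applied to a compact exhaustion of \(F\cup\rho\), the point \(y\) is fixed by \(\Mod(F\cup\rho)\).

Part~\ref{band1} now follows from Lemma~\ref{unique}, since \(Q_\rho\) is a pointwise limit of means. This also proves part~\ref{band2}, except when \(\rho'\) lies above \(\rho\). In that case we run the tube downwards, which yields the same point \(Q_\rho x\) by uniqueness.
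\end{proof}

\begin{proof}[Proof of Theorem~\ref{rows}]
Let \(x\) be fixed by \(\Mod(L)\times\Mod(R)\). Let \(\rho_k\) be the band along the right half of the curve of \(u_k\), so that \(u_k\in K_{\rho_k}\). Define
\[
p_0\coloneqq x,\qquad p_{k+1}\coloneqq Q_{\rho_k}p_k.
\]
By Lemma~\ref{band}(\ref{band2}), the point \(p_k\) is fixed by \(K_{\rho_0},\dotsc,K_{\rho_{k-1}}\). It is also fixed by \(\Mod(R_{[k,k+1]})\), which fixes \(x\) and commutes with these groups. We claim that
\begin{equation}\label{geometric}
\norm{p_{k+2}-p_{k+1}}\leq\vartheta\norm{p_{k+1}-p_k}.
\end{equation}

Let \(\rho\) be the planar band in \(R_{[k,k+1]}\) that surrounds \(\rho_k\) and \(\rho_{k+1}\) but no further foot. Write \(Q_1,Q_2,Q_3\) for the retractions of \(\rho_k,\rho_{k+1},\rho\), respectively, and put \(p\coloneqq p_k\). The three bands are non-separating in \(R_{[k,k+1]}\). By (F2), after sliding their ends along the seam, the corresponding groups are conjugate under \(\Mod(R_{[k,k+1]})\). This group fixes \(p\), so by uniqueness the three distances \(\norm{p-Q_ip}\) are equal.

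The union of \(L\) with any two of the three bands is isotopic to one and the same subsurface \(N\). Namely, \(N\) is the union of \(L\), \(\rho\), and the planar region between them, with the two feet removed. By Lemma~\ref{band}(\ref{band2}), each of the points
\[
Q_2Q_1p,\quad Q_1Q_2p,\quad Q_3Q_1p,\quad Q_3Q_2p
\]
is fixed by \(\Mod(N)\), and each lies in the closed convex hull of \(\Mod(N)p\). By Lemma~\ref{unique}, they all equal \(p_{k+2}\). With this point as origin, the \(Q_i\) are linear projections of norm at most \(1\) on \(\Fix(\Mod(L))\). Lemma~\ref{three} now gives \eqref{geometric}.

If \(J\subseteq[0,n-1]\), then \(u_J\) fixes \(p_n\), so that
\[
\norm{u_Jx-x}\leq2\norm{x-p_n}\leq\frac{2}{1-\vartheta}\norm{x-p_1}\leq C\norm{vx-x},
\]
where \(v\) is given by Lemma~\ref{band}(\ref{band1}) for \(\rho_0\). Since \(v\) is a fixed word in \(u_0\) and the \(\cZ_k\), the right-hand side is at most \(C\norm{u_0x-x}\). General \(J\) follow by translation, because \(\norm{u_kx-x}\) does not depend on \(k\).
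\end{proof}

\section{Construction of fixed points}\label{sec4}

We now combine the two ladders. In this section, \emph{large} means larger than a threshold that does not depend on the action.

\subsection{Almost fixed points for subsurfaces}
We first almost fix a subsurface by borrowing handles from its complement. Put \(h^+\coloneqq\lceil h(\log h)^2\rceil\).

\begin{proposition}\label{subsurface}
Let \(h\) be large. For every regular action of \(\Mod(\Sigma_{h^+})\) and every point \(x\), there is a point \(y\) with
\[
\norm{y-x}\leq h^{8q+6}D_{h^+}(x),\qquad D_h(y)\leq h^{-1}D_{h^+}(x).
\]
\end{proposition}

\begin{proof}
Put \(D\coloneqq D_{h^+}(x)\), \(n\coloneqq\lfloor(\log h)^2/4\rfloor\), and \(g'\coloneqq2h+(3h-1)n\), so that \(g'<h^+\). Below, \(\gamma\) ranges over the \(3h-1\) curves defining \(\cS_h\).

Let us first build a tube for each \(\gamma\). In the rectangle \([0,g']\times[-2,1]\), place \(A\coloneqq\Sigma_h\) at the upper left and its mirror image at the upper right. Join the ends of the arcs \(\alpha_\gamma\subset A\) to their mirror images by nested U-shaped polygonal paths below height \(-1\). Together with the arcs and their mirror images, these form pairwise disjoint simple closed curves \(\hat\gamma\).

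Divide a thin annular neighbourhood of each \(\hat\gamma\) into \(n\) parallel annuli, and attach a small handle to each of these, giving each new handle its own middle column. We obtain pairwise disjoint copies \(W^\gamma\) of \(W_{[1,n]}\), in which we take \(\sigma\) to lie in \(A\). The segment \(\beta_\gamma\) meets \(\hat\gamma\) only at its ends, both times from the same side; we number the layers starting from that side. Since every column contains exactly one handle, we may identify the whole surface with \(\Sigma_{g'}\subset\Sigma_{h^+}\), column by column, so that \(A\) corresponds to \(\Sigma_h\).

Let \(Y^\gamma\) be the union of the first three layers of \(W^\gamma\) with a thin strip along \(\beta_\gamma\). It is a copy of a fixed surface \(Y\) of genus \(3\) with three boundary components, one of which is isotopic to \(\gamma\). Fix a finite generating set \(\cF\) of \(\Mod(Y\setminus\sigma)\). By Lemma~\ref{generation} and (F6), the twist about that boundary component is a fixed word in \(\cF\cup\{u_1\}\) with exponent sum zero in every letter.

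Write \(u_k^\gamma\), \(\cZ_k^\gamma\), \(\cF^\gamma\), and \(\nu^\gamma\) for the images of \(u_k\), \(\cZ_k\), \(\cF\), and \(\nu_{[1,n]}\). Let \(\cT\) be the union of all the \(\cZ_k^\gamma\) and \(\cF^\gamma\). These data have the following properties.
\begin{enumerate}
\item[(a)] All the \(u_k^\gamma\) commute with one another. For each \(\gamma\), the twist \(t_\gamma\) commutes with all the \(u_k^\gamma\), and \(\cF^\gamma\) commutes with \(u_k^\gamma\) for \(k>3\).
\item[(b)] The set \(\cT\) commutes with \(\Mod(A)\). Indeed, \(W^\gamma\setminus\sigma\) and \(Y^\gamma\setminus\sigma\) can be isotoped off \(A\).
\item[(c)] The set \(\cT\) and the set of all \(u_k^\gamma\) each have at most \(h^2\) elements, and these elements have word length at most \(h^3\) in \(\cS_{h^+}\).
\end{enumerate}
To see (c), note that each element in question is the image of a fixed product of Dehn twists in \(W_{[0,1]}\) or \(Y\). These two surfaces retract onto fixed graphs. We can embed each edge of these graphs, and draw each cutting arc, with boundedly many straight segments and straight passages over handles. Each twist curve is therefore homotopic to a loop that crosses the cutting arcs at most \(Cg'\) times. By Lemma~\ref{length}, the word lengths are at most \(C(g')^2\leq h^3\).

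Now put \(T\coloneqq\lceil h^{8q+2}\rceil\) and \(E\coloneqq E_{\cT,T}\), and define
\[
y\coloneqq E\prod_\gamma\nu^\gamma x.
\]
By (c) and \eqref{triv1}, we have \(\norm{y-x}\leq(Th^3+h^5)D\leq h^{8q+6}D\).

Fix \(\gamma\), and put \(x'\coloneqq\prod_{\gamma'\neq\gamma}\nu^{\gamma'}x\). By (c), every element of \(\cF^\gamma\cup\{u_1^\gamma\}\) moves \(x'\) by at most \(3h^5D\). By (a) and (b),
\[
t_\gamma y-y=\bar E\bar\nu^\gamma(t_\gamma x'-x').
\]
Let \(f\) be a functional of norm at most \(1\), and put \(w\coloneqq f\circ\bar E\circ\bar\nu^\gamma\). We work in the contragredient representation, with its invariant \((q,c)\)-convex norm. By Lemma~\ref{estimates}(\ref{heat}) for \(\cT^{-1}\), the elements of \(\cT\) move \(f\circ\bar E\) by at most \(Ch^{-8}\). We may therefore apply Proposition~\ref{decay} to \(f\circ\bar E\) and the inverted tube ladder, with \(I=[1,3]\). It shows that every element of \(\cF^\gamma\cup\{u_1^\gamma\}\) moves \(w\) by at most \(C(h^{-8}+\theta^n)\leq Ch^{-8}\).

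Finally, the function \(\phi(s)\coloneqq w(sx'-x')\) satisfies
\[
\phi(s_1s_2)-\phi(s_1)-\phi(s_2)=(w\circ\bar s_1-w)(s_2x'-x').
\]
On words of bounded length in \(\cF^\gamma\cup\{u_1^\gamma\}\), it is therefore additive up to an error of at most \(Ch^{-8}h^5D\). Since \(t_\gamma\) is such a word with zero exponent sums,
\[
|f(t_\gamma y-y)|=|\phi(t_\gamma)|\leq Ch^{-3}D\leq h^{-1}D.
\]
Taking the supremum over \(f\) and \(\gamma\) completes the proof.
\end{proof}

The point just constructed is obtained by averaging outside \(\Sigma_h\). To treat many subsurfaces at once, we must average inside \(\Sigma_h\) instead.

\begin{corollary}\label{inside}
There is a constant \(\kappa\) with the following property. For large \(h\), there is a mean \(E_h\), supported on words of length at most \(h^\kappa\) in \(\cS_h\), such that
\[
D_h(E_hx)\leq h^{-1}D_{h^2}(x)
\]
for every regular action of \(\Mod(\Sigma_{h^2})\) and every point \(x\).
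\end{corollary}

\begin{proof}
Put \(D\coloneqq D_{h^2}(x)\), \(\lambda\coloneqq16q+13\), \(\kappa\coloneqq\lceil q(\lambda+2)\rceil+1\), and \(k\coloneqq\kappa+2\). Define \(h_0\coloneqq h\) and \(h_{i+1}\coloneqq h_i^+\). For large \(h\), we have \(h_k\leq h^2\). Applying Proposition~\ref{subsurface} successively to \(h_{k-1},\dotsc,h_0\), we find a point \(y\) with
\[
\norm{y-x}\leq kh^{16q+12}D\leq h^\lambda D,\qquad D_h(y)\leq h^{-k}D.
\]
Let \(E_h\coloneqq E_{\cS_h,h^\kappa}\). For \(s\in\cS_h\), Lemma~\ref{estimates}(\ref{heat}) and \eqref{triv1} give
\begin{align*}
\norm{sE_hx-E_hx}&\leq\norm{(\bar s-1)\bar E_h(x-y)}+\norm{sE_hy-E_hy}\\
&\leq\bigl(3c^{-1}h^{1-\kappa}\bigr)^{1/q}h^\lambda D+(1+2h^\kappa)h^{-k}D\leq Ch^{-2}D.\qedhere
\end{align*}
\end{proof}

\subsection{Gluing of subsurfaces}
All losses so far are polynomial, so that the double row ladder can absorb them.

\begin{theorem}\label{halving}
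For large \(g\), there is a mean \(\Xi\) in \(\Mod(\Sigma_g)\) such that
\[
D_g(\Xi x)\leq\tfrac12D_g(x)
\]
for every regular action and every point \(x\). Consequently, \(\Xi^ix\) converges to a fixed point.
\end{theorem}

\begin{proof}
Let \(h\) be large, let \(g\geq8h^2\), and put \(D\coloneqq D_g(x)\). Divide the columns of \(\Sigma_g\) into consecutive blocks of sizes \(h_j\in[h,2h]\). Each block is an initial or a terminal segment of a run of \(h_j^2\) consecutive columns. Corollary~\ref{inside}, applied after a half-turn of the run if necessary, gives a mean \(E^{(j)}\) supported in the \(j\)-th block. These means commute; put \(x_1\coloneqq\prod_jE^{(j)}x\).

By \eqref{triv2}, every element of \(\cS_g\) supported in a block moves \(x_1\) by at most \(h^{-1}D\). The remaining generators are the twists \(t_{c_m}\), where \(m\) is the last column of a block other than the final one. Such a twist commutes with all but two of the \(E^{(j)}\). By \eqref{triv1} and \eqref{triv2}, it therefore moves \(x_1\) by at most \((1+4(2h)^\kappa)D\).

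Let \(n\coloneqq\lfloor h/2\rfloor\). At each junction \(m\), fold a copy of \(S_{[1,n]}\) as in \S\ref{doublerow}, and let \(\nu^{(m)}\) be the image of the mean \(\nu_{[1,n]}\) of the double row ladder. The copies occupy disjoint sets of columns, so these means commute. Put
\[
\Xi\coloneqq\prod_m\nu^{(m)}\prod_jE^{(j)}.
\]

Every junction twist is the element \(u_1\) of its ladder. Every other element of \(\cS_g\) commutes with all but at most one of the twists \(u_k\) of all the ladders together. Indeed, \(a_i\) meets none of their curves, \(b_i\) meets only the one that uses handle \(i\), and \(c_i\) surrounds at most one of the feet in use unless \(i\) is a junction.

Thus, to estimate how far a given generator moves \(\Xi x\), we may discard all but one of the \(\nu^{(m)}\) by \eqref{triv2}. Theorem~\ref{rows} and Proposition~\ref{decay}, applied to \(x_1\) with \(\delta=Ch^{-1}D\), now give
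\[
D_g(\Xi x)\leq C\bigl(h^{-1}+\theta^nh^\kappa\bigr)D,
\]
where \(C\) and \(\theta<1\) are independent of \(h\) and \(g\). For large \(h\), this is at most \(D/2\).

Since \(\Xi\) is finitely supported, \(\norm{\Xi x-x}\) is bounded by a constant multiple of \(D_g(x)\). Hence \((\Xi^ix)_i\) is a Cauchy sequence, and its limit is fixed by \(\cS_g\).
\end{proof}

It only remains to renorm.

\begin{proof}[Proof of Theorem~\ref{main}]
The mapping class group of the closed surface is a quotient of \(\Mod(\Sigma_g)\), so it suffices to treat the latter. Suppose that, for infinitely many \(g\), it has an affine action without fixed point on a space \(X_g\) as in the statement, with linear part \(\pi_g\).

The \(\ell^2\)-sum \(X\) of the \(X_g\) is uniformly convex by a theorem of Day~\cite{Da}, so that \(X\oplus X^\ast\) is superreflexive. By Pisier's theorem, there are \(q\) and \(c_0\) such that all the \(X_g\) and \(X_g^\ast\) carry \((q,c_0)\)-convex norms \(|\cdot|\), uniformly equivalent to the given ones. Let \(M'\) be a uniform bound for the \(\pi_g\) and their contragredients in these norms.

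As in~\cite{BFGM}, put \(|v|'\coloneqq\sup_s|\pi_g(s)v|\). This norm is invariant, and \(|\pi_g(s)v|\geq|v|'/M'\) for all \(s\). Applying \eqref{convex} to \(\pi_g(s)v\) and \(\pi_g(s)w\), and taking the supremum over \(s\), shows that it is \((q,c_0/(M')^q)\)-convex. The same construction applies to \(X_g^\ast\). After this renorming, all our actions are \((q,c,\Lambda)\)-regular for a single triple \((q,c,\Lambda)\). This contradicts Theorem~\ref{halving}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The spaces in the first assertion have a common modulus of convexity by Clarkson's inequalities~\cite[\S5]{PX}.

For the second, let \(V\) be the \(\ell^2\)-sum, over the countably many isomorphism classes of finite transitive \(G\)-sets \(\Omega\), of the spaces of functions \(\Omega\to X\) of mean zero. It is a closed subspace of the uniformly convex space \(\ell^2(X)\), and it has no non-zero invariant vector. By Theorem~\ref{main}, the coboundary map from \(V\) to the Banach space of \(1\)-cocycles is bijective. The open mapping theorem gives the inequality.

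For the third, Bourdon--Pajot~\cite{BP} proved that a non-elementary hyperbolic group \(H\) has \(H^1(H,\ell^p(H))\neq0\) whenever \(p>1\) exceeds the Ahlfors-regular conformal dimension of its boundary. Now apply the first assertion with \(p=P\).
\end{proof}

\appendix
\section{Word lengths of Dehn twists}

Here we prove the estimate used in Proposition~\ref{subsurface}. What matters is that its dependence on the genus is polynomial.

\begin{lemma}\label{length}
There is an absolute constant \(C\) with the following property. Let \(\gamma\) be a simple closed curve in \(\Sigma_{g-1}\subset\Sigma_g\) that is homotopic to a loop crossing the cutting arcs at most \(\ell\) times. Then \(t_\gamma\) has word length at most \(C(g\ell+\ell^2)\) in \(\cS_g\).
\end{lemma}

\begin{proof}
We may assume that \(\gamma\) is not null-homotopic. Base \(\pi_1(\Sigma_{g-1})\) at the upper right corner, and use the free basis of simple loops dual to the cutting arcs. Put \(\gamma\) in minimal position with respect to these arcs, and join it to the base point by a path that crosses neither the arcs nor \(\gamma\). This gives a simple based loop of word length at most \(\ell\).

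Write \(a\coloneqq a_g\) and \(b\coloneqq b_g\), and join the base point to \(a\) by a path missing \(b\). Adding a neighbourhood of this path and a collar of \(a\) to \(\Sigma_{g-1}\) yields a subsurface with the extra boundary component \(a\), to which we apply (F4). Up to inversion and powers of \(t_a\), a simple based loop \(\xi\) corresponds to \(p_\xi\coloneqq t_{\xi'}t_\xi^{-1}\), where \(\xi'\) is the band sum of \(\xi\) and \(a\). Hence
\[
p_\gamma=w\,t_a^{\,j},
\]
where \(j\in\bZ\) and \(w\) is a word of length at most \(\ell\) in the elements \(p_\xi^{\pm1}\) for basis loops \(\xi\). For the two basis loops of handle \(g-1\), the length of \(p_\xi\) is bounded. The other \(p_\xi\) are obtained from these by conjugating with at most \(g\) exchanges of adjacent handles, each of bounded length. Thus \(w\) has length at most \(Cg\ell\).

To bound \(j\), we let these elements act on homology. For \(v\in H_1(\Sigma_{g-1})\) and \(m\in\bZ\),
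\[
p_\xi^{\pm1}\bigl([b]+v+m[a]\bigr)=[b]+(v\pm[\xi])+\bigl(m\pm1\pm\langle v,[\xi]\rangle\bigr)[a],
\]
with suitable signs, and \([a]\) is fixed. The coefficient of \([a]\) in \(w[b]\) therefore has absolute value at most \(C\ell^2\), while in \(p_\gamma[b]\) it is \(\pm1\). It follows that \(|j|\leq C\ell^2\), so that \(p_\gamma\) has length at most \(C(g\ell+\ell^2)\).

Finally, \(b\) misses \(\gamma\) and meets \(\gamma'\) once, so that \(t_bp_\gamma(b)=\gamma'\) by (F3). Hence
\[
t_\gamma=p_\gamma^{-1}t_{\gamma'}=p_\gamma^{-1}(t_bp_\gamma)\,t_b\,(t_bp_\gamma)^{-1}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} J.~E. Andersen, \emph{Mapping class groups do not have Kazhdan's property (T)}, preprint (2007), arXiv:0706.2184.

\bibitem{BFGM} U.~Bader, A.~Furman, T.~Gelander, and N.~Monod, \emph{Property (T) and rigidity for actions on Banach spaces}, Acta Math. \textbf{198} (2007), 57--105.

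\bibitem{BP} M.~Bourdon and H.~Pajot, \emph{Cohomologie \(\ell_p\) et espaces de Besov}, J. Reine Angew. Math. \textbf{558} (2003), 85--108.

\bibitem{Da} M.~M. Day, \emph{Some more uniformly convex spaces}, Bull. Amer. Math. Soc. \textbf{47} (1941), 504--507.

\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{Iv} N.~V. Ivanov, \emph{Fifteen problems about the mapping class groups}, Problems on mapping class groups and related topics, Proc. Sympos. Pure Math., vol.~74, Amer. Math. Soc., 2006, pp.~71--80.

\bibitem{Ko} M.~Korkmaz, \emph{Low-dimensional homology groups of mapping class groups: a survey}, Turkish J. Math. \textbf{26} (2002), 101--114.

\bibitem{dLdlS} T.~de~Laat and M.~de~la~Salle, \emph{Actions of higher rank groups on uniformly convex Banach spaces}, preprint (2023), arXiv:2303.01405.

\bibitem{No} P.~W. Nowak, \emph{Property (T) and nonlinearity of mapping class group quotients}, preprint (2026), arXiv:2609.12196.

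\bibitem{Opp} I.~Oppenheim, \emph{Banach property (T) for \(\mathrm{SL}_n(\bZ)\) and its applications}, Invent. Math. \textbf{234} (2023), 893--930.

\bibitem{Pi} G.~Pisier, \emph{Martingales with values in uniformly convex spaces}, Israel J. Math. \textbf{20} (1975), 326--350.

\bibitem{PX} G.~Pisier and Q.~Xu, \emph{Non-commutative \(L^p\)-spaces}, Handbook of the geometry of Banach spaces, vol.~2, North-Holland, 2003, pp.~1459--1517.

\bibitem{SS} R.~Sauer and E.~Schesler, \emph{Higher Brin--Thompson groups are Kazhdan}, with an appendix by F.~Fournier-Facio, preprint (2026), arXiv:2610.09524.

\bibitem{Sh} Y.~Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000), 1--54.

\bibitem{Ya} Yang, \emph{A complete classification of Kazhdan's property (T) and virtual first Betti numbers for mapping class groups}, preprint (2026), Hexagon:2612.01223v1, as cited in arXiv:2612.44444.

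\bibitem{Yu} G.~Yu, \emph{Hyperbolic groups admit proper affine isometric actions on \(\ell^p\)-spaces}, Geom. Funct. Anal. \textbf{15} (2005), 1144--1151.

\end{thebibliography}

\end{document}
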